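\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ur}[1]{U^{\mathrm{nc}}_{#1,\mathrm{red}}}
\newcommand{\hs}{\mathbin{\#}}

\title[The unitary dual group and reduced free products]{The unitary dual group and the classification of reduced free products by $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the reduced $C^*$-algebra which the free Haar trace attaches to the unitary dual group $U\langle n\rangle$, and more generally the tracial reduced $C^*$-algebras of finite graphs of finite-dimensional $C^*$-algebras. This class contains the reduced free products of finite-dimensional algebras and the reduced $C^*$-algebras of finitely generated virtually free groups. We prove that its simple infinite-dimensional members, none of which is nuclear, are classified by their $K$-groups, the class of the unit and the trace. It follows that the reduced $C^*$-algebra of $U\langle n\rangle$ does not depend on $n\geq 2$, and that a free product of $r\geq 2$ such algebras is $C^*_r(\F_r)$. We also determine the isomorphisms among free products of two matrix algebras, and among the reduced $C^*$-algebras of free products of finite and cyclic groups.
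\end{abstract}

\maketitle

\section*{Introduction}

Let $U_n^{\mathrm{nc}}$ be the universal $*$-algebra generated by the entries of a unitary $n\times n$ matrix, introduced by Brown~\cite{Brown}. It is the algebra of functions on Voiculescu's unitary dual group $U\langle n\rangle$~\cite{Voi}. C\'ebron and Ulrich~\cite{CU} showed that $U\langle n\rangle$ has no Haar state when $n\geq2$, but that it has a Haar trace for the free convolution, which is the state considered by McClanahan~\cite{McC}. The GNS construction therefore gives $U\langle n\rangle$ a reduced $C^*$-algebra $\Ur n$, and $M_n(\Ur n)$ is the reduced free product $M_n(\C)*C(\T)$. One would like to know what this algebra remembers of the dual group. Its two $K$-groups are equal to $\Z$ for every $n$, so they give no information.

This is an instance of the isomorphism problem for reduced free products. A good deal is known about these algebras: simplicity~\cite{Avi}, stable rank~\cite{DHR}, comparison~\cite{DR,Rob} and $K$-theory~\cite{FG,HP}. Since the work of Pimsner and Voiculescu~\cite{PV}, $K$-theory has been the standard way to tell them apart. Whether it is a complete invariant is another matter, because the Elliott classification applies only to nuclear algebras (see~\cite{Win}). Hirshberg and Phillips~\cite{HiP} obtained isomorphisms between certain infinite reduced free products. For von Neumann algebras, Dykema~\cite{Dyk} described the free products of finite-dimensional algebras in terms of interpolated free group factors, and these factors have recently been proved isomorphic~\cite{OAI} (see also~\cite{Shl}). The corresponding statement for the algebras $C^*_r(\F_n)$ is false, by~\cite{PV}.

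In the present paper, we prove that \emph{$K$-theory is the only obstruction}. We consider the tracial reduced $C^*$-algebras of finite graphs of finite-dimensional algebras, which we call \emph{Bass--Serre algebras}. Theorem~\ref{main} says that two simple infinite-dimensional Bass--Serre algebras are isomorphic if and only if they have the same invariant $(K_0,[1],\tau_*,K_1)$. To our knowledge, no such classification was known for finite reduced free products. Here are some consequences, where $n,m\geq 2$:
\begin{gather*}
\Ur n\cong\Ur m,\qquad \Ur n*\Ur m\cong C^*_r(\F_2),\\
M_2(\C)*M_{15}(\C)\cong M_5(\C)*M_6(\C),\qquad C^*_r(\mathrm{PSL}_2(\Z))\cong C^*_r(\Z/2*\mathfrak S_3).
\end{gather*}

The proof has two parts. Let $A^\sharp$ be the free product of $A$ with a sequence of semicircular variables. We first show that, once these variables are present, attaching a free partial isometry between projections $p$ and $q$ depends only on the class $[p]-[q]$. A Bass--Serre algebra can then be manipulated like a presentation of its group $K_0$, and this classifies the algebras $A^\sharp$. The invariance of Haar unitaries under translation, which is the defining property of the Haar trace, is used throughout. We then show that $A\cong A^\sharp$ when $A$ is a simple infinite-dimensional Bass--Serre algebra.

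The second part takes three ideas from~\cite{OAI}: to absorb a free generator by automorphisms which barely move the other generators, to obtain these automorphisms from trace-preserving polynomial flows, and to use a small cocycle with a nearly prescribed value on a long word. For the last point we follow the central limit argument of~\cite[Section~3]{Shl}. The generator absorbed in~\cite{OAI} is a Haar unitary, and its $K_1$-class rules out a $C^*$-algebraic version. We instead dissipate a semicircular variable in operator norm, and we do so over an arbitrary coefficient algebra. All the statements needed from this circle of ideas are proved below.

Section~\ref{prelim} introduces Bass--Serre algebras and computes their $K$-theory. Section~\ref{stab} studies the algebras $A^\sharp$. In Section~\ref{absorb}, we prove the absorption theorem. In Section~\ref{classif}, we prove the classification and work out the examples.

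\section{Preliminaries}\label{prelim}

We fix our conventions and describe the two operations from which all our algebras are built. The main reference for free probability is~\cite{NS}.

\subsection{Tracial algebras}
A \emph{tracial algebra} is a unital $C^*$-algebra $A$ with a faithful finite trace $\tau$, not necessarily normalized. Except for auxiliary von Neumann algebras, all algebras are separable. We extend $\tau$ to $M_\infty(A)=\bigcup_kM_k(A)$ by $\tau\otimes\mathrm{Tr}$, and we write $1_k$ for the unit of $M_k(A)$. For a nonzero projection $p\in M_\infty(A)$, we set $A_p=pM_\infty(A)p$. Distributions and freeness in $A_p$ refer to the state $\tau/\tau(p)$.

The inclusions and isomorphisms which we construct preserve the traces. An isomorphism is \emph{over $A$} if it is the identity on $A$. Since the traces are faithful, two families with the same $*$-distribution generate isomorphic $C^*$-algebras. The symbol $*$ denotes the reduced free product, and
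$$A^\sharp=A*C^*(s_1,s_2,\ldots),$$
where the $s_j$ are free semicircular variables.

\begin{thm}[\cite{Avi,DHR}]\label{avitzour}
If $A_1$ contains a unitary of trace zero and $A_2$ contains two orthogonal unitaries of trace zero, then $A_1*A_2$ is simple, has a unique tracial state and has stable rank one.
\end{thm}

This applies to $A^\sharp=(A*C^*(s_1))*C^*(s_2,\ldots)$. In particular, $A^\sharp$ has \emph{cancellation}: two projections of $M_\infty(A^\sharp)$ with the same class in $K_0$ are equivalent.

If $A\subset N$ and $x\in M_\infty(N)$, we write $A[x]$ for the $C^*$-algebra generated by $A$ and the entries of $x$. A nonzero projection $p$ is \emph{diffuse} in $A$ if $A_p$ contains a Haar unitary, and \emph{large} in $A$ if it dominates a diffuse projection.

\begin{lm}\label{diffuse}
Let $q\in M_\infty(A)$ be a projection, and let $e\in N_q$ be a nonzero projection free from $A_q$.
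\begin{enumerate}
\item If $q$ is diffuse in $A$, then $e$ is diffuse in $A[e]$.
\item If $e\neq q$ and $e'\in A_q$ is a projection other than $0$ and $q$, then $e$ and $e'$ are large in $A[e]$. If moreover $\tau(e)+\tau(e')>\tau(q)$, then $e$ strictly dominates a diffuse projection.
\end{enumerate}
\end{lm}
\begin{proof}
A self-adjoint element $y$ with continuous distribution function $\Phi$ gives a Haar unitary $e^{2\pi i\Phi(y)}$. If $z\in A_q$ is a Haar unitary, the law of $e(z+z^*)e$ is a dilated free convolution power of the arcsine law~\cite[Lecture~14]{NS}, and it has no atoms~\cite{BB}. This proves (1).

The law of $ee'e$ in the corner $e$ consists of a nonzero absolutely continuous part on an interval, and possibly of atoms at $0$ and $1$ which lie outside this interval~\cite[Example~3.6.7]{VDN}. There is an atom at $1$ when $\tau(e)+\tau(e')>\tau(q)$. The spectral projection of the interval belongs to $M_\infty(A[e])$ and is diffuse. The roles of $e$ and $e'$ are symmetric.
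\end{proof}

\subsection{Loops and edges}
Let $p\in M_k(A)$ be a nonzero projection. We say that $x\in N_p$ is \emph{free over $A$ at $p$} if it is $*$-free from $A_p$. Equivalently, $x$ and $M_k(A)$ are free with amalgamation over $\C p+\C(1_k-p)$. Such an $x$ exists with any prescribed distribution, and this distribution determines $A[x]$ over $A$.

Suppose that $x$ and $y$ are free over $A$, at possibly different projections. By associativity of amalgamated free products, $y$ is free over $A[x]$ exactly when $A[x]$ and $A[y]$ are free with amalgamation over the weak closure of $A$. Thus
\begin{equation}\label{sym}
y\text{ is free over }A[x]\quad\Longleftrightarrow\quad x\text{ is free over }A[y].
\end{equation}

\begin{defi}
Let $p,q\in M_\infty(A)$ be nonzero projections.
\begin{enumerate}
\item A \emph{loop} at $p$ is a semicircular variable of variance $\tau(p)$ which is free over $A$ at $p$.
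\item Assume that $\tau(p)\leq\tau(q)$. Choose a tracial algebra $M\supset A$, an element $w\in M_\infty(M)$ with $w^*w=p$ and $ww^*\leq q$, and a Haar unitary $U$ free over $M$ at $q$. We call $v=Uw$ a \emph{free isometry} over $A$ from $p$ into $q$.
\item If $\tau(p)=\tau(q)$, we call $v$ an \emph{edge} from $p$ to $q$. The projections $p=v^*v$ and $q=vv^*$ are its \emph{ends}, and $[p]-[q]\in K_0(A)$ is its \emph{class}.
\end{enumerate}
\end{defi}

Any II$_1$ factor containing $A$ can serve as $M$. Attaching an edge is a reduced HNN extension in the sense of~\cite{Ueda}. When several elements are attached, each one is understood to be attached over the algebra generated by the previous ones.

\begin{prop}\label{rules}
Let $v$ be a free isometry over $A$ from $p$ into $q$.
\begin{enumerate}
\item The joint distribution of $A$ and $v$ does not depend on the choices. It is unchanged when $v$ is multiplied on the left by a unitary of $A_q$. Replacing $p$ and $q$ by equivalent projections does not change $A[v]$ over $A$. The adjoint of an edge is an edge.
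\item The algebra $vA_pv^*+\C q$ is free from $A_q$.
\item Loops and free isometries along projections of $M_\infty(A)$ can be attached in any order.
\item If $p=p_1+p_2$ with nonzero projections $p_1,p_2\in M_\infty(A)$, then $vp_1$ is a free isometry over $A$, and $vp_2$ is a free isometry over $A[vp_1]$ from $p_2$ into $q-vp_1v^*$.
\item The distribution of edges $v_1,\ldots,v_m$ with given ends in $M_\infty(A)$ is characterized by
$$\tau(a_0v_{j_1}^{\epsilon_1}a_1\cdots v_{j_l}^{\epsilon_l}a_l)=0\qquad(l\geq1,\ a_i\in M_\infty(A),\ \epsilon_i\in\{1,*\})$$
whenever every subword of the form $v_jav_j^*$ or $v_j^*av_j$ has trace zero.
\end{enumerate}
\end{prop}
\begin{proof}
If $z\in M_q$ is unitary, then $Uz$ and $zU$ are again Haar unitaries free over $M$. Two choices $(M,w)$ and $(M',w')$ embed over $A$ in a common II$_1$ factor, in which $w'=zw$ for such a unitary $z$. This gives the first two claims of (1). The other two follow from $avb=(aUa^*)(awb)$, for partial isometries with $a^*a=q$ and $bb^*=p$, and from $v^*=(w^*U^*w)w^*$. Item (2) holds because $UM_qU^*$ is free from $M_q$. For (3), use the same $M$ for all the elements and apply~\eqref{sym}.

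For (4), set $w_i=wp_i$ and $q_2=q-w_1w_1^*$. Let $U'$ be a Haar unitary free over $M[U]$ at $q_2$. By~\eqref{sym}, $U$ is free over $M[U']$. By (1), we may therefore replace $v$ by $U(w_1+U'w_2)$. Then $vp_1=Uw_1$ and $vp_2=(UU'U^*)(Uw_2)$. Here $Uw_2\in M_\infty(M[U])$, and $UU'U^*$ is a Haar unitary free over $M[U]$ at $Uq_2U^*=q-vp_1v^*$.

For (5), a word in a free Haar unitary $U$ has trace zero when every coefficient placed between $U$ and $U^*$, in either order, is centered. This is the case $m=1$, and the general case follows by induction on $m$. Conversely, every word is a combination of words as in (5) and of an element of $M_\infty(A)$, so (5) determines the distribution.
\end{proof}

We refer to (4) as \emph{splitting} $v$. Passing to the adjoint, an edge can be split along a decomposition of either of its ends.

\subsection{Bass--Serre algebras}\label{examples}
\begin{defi}
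Let $F$ be a finite-dimensional tracial algebra, and let $v_1,\ldots,v_m$ be edges with ends in $M_\infty(F)$. A \emph{Bass--Serre algebra} is an algebra $F[v_1,\ldots,v_m]_e$, where $e\in M_\infty(F[v_1,\ldots,v_m])$ is a full projection. We normalize the trace so that $\tau(e)=1$.
\end{defi}

These are full corners of fundamental $C^*$-algebras of graphs of algebras in the sense of~\cite{FF}. Let us give three families of examples.

\emph{Unitary dual groups.} Let $v$ be an edge over $\C$ from $1_n$ to $1_n$, that is, a Haar unitary free from $M_n(\C)$. By~\cite[Section~2.5]{CU}, the distribution of its entries is the free Haar trace of $U\langle n\rangle$. Hence $\Ur n=\C[v]$.

\emph{Free products.} Let $e\in M_\infty(A)$ and $e'\in M_\infty(A')$ have trace $1$, and let $v$ be an edge over $A\oplus A'$ from $e'$ to $e$. By Proposition~\ref{rules}(2), we have $(A\oplus A')[v]_e=A_e*A'_{e'}$. Thus every finite free product of finite-dimensional tracial algebras, of copies of $C(\T)$ and of algebras $\Ur n$ is a Bass--Serre algebra.

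\emph{Virtually free groups.} A finitely generated virtually free group $\Gamma$ is the fundamental group of a finite graph of finite groups (see~\cite{SW}). Let $F$ be the direct sum of the algebras of the vertex groups, with their canonical traces. In the reduced algebra of the fundamental groupoid, each edge $y$ of the graph gives a partial isometry which intertwines two copies of the algebra $\C[\Gamma_y]$ of its edge group. Cut this partial isometry by one minimal projection in each simple summand of $\C[\Gamma_y]$. The resulting elements generate the algebra together with $F$, and they satisfy Proposition~\ref{rules}(5) by the normal form theorem. The corner at a vertex is $C^*_r(\Gamma)$, which is therefore a Bass--Serre algebra.

\subsection{$K$-theory}
\begin{prop}\label{ktheory}
Let $x_j\in K_0(F)$ be the class of $v_j$. The inclusion of $F$ induces an isomorphism
$$K_0(F)/\langle x_1,\ldots,x_m\rangle\cong K_0(F[v_1,\ldots,v_m]),$$
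and $K_1(F[v_1,\ldots,v_m])$ is free abelian of rank $m-\operatorname{rank}\langle x_1,\ldots,x_m\rangle$.
\end{prop}
\begin{proof}
For a reduced free product $A_1*_DA_2$ with faithful conditional expectations, Fima and Germain~\cite{FG} establish the six-term exact sequence with terms $K_*(D)$, $K_*(A_1)\oplus K_*(A_2)$ and $K_*(A_1*_DA_2)$. Let $v$ be an edge over $A$ from $p$ to $q$. We may assume that $p\perp q$ and $p+q<1_k$. Proposition~\ref{rules}(5) gives $M_k(A[v])=M_k(A)*_{\C^3}(M_2(\C)\oplus\C)$, and the sequence becomes
$$0\to K_1(A)\to K_1(A[v])\to\Z\xrightarrow{[p]-[q]}K_0(A)\to K_0(A[v])\to0.$$
We conclude by induction on $m$.
\end{proof}

\section{Free stabilization}\label{stab}

In this section, $A$ is an arbitrary tracial algebra. Our aim is the following statement, which allows us to compute with edges as with elements of $K_0(A)$.

\begin{thm}\label{class}
If two edges $v$ and $v'$ over $A$ have the same class, then $A[v]^\sharp\cong A[v']^\sharp$ over $A$.
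\end{thm}

We first list some attachments which have no effect after stabilization.

\begin{lm}\label{swindle}
Let $p,q\in M_\infty(A)$ be nonzero projections.
\begin{enumerate}
\item If $A'$ is obtained from $A$ by attaching at most countably many loops at $p$, then $(A')^\sharp\cong A^\sharp$ over $A$.
\item If $p$ is full, attaching an infinite sequence of loops at $p$ gives $A^\sharp$, up to an isomorphism over $A$. Consequently $(A^\sharp)_p\cong(A_p)^\sharp$ over $A_p$.
\item If $\tau(p)<\tau(q)$ and $v$ is a free isometry from $p$ into $q$, then $A[v]^\sharp\cong A^\sharp$ over $A$. In particular, $p$ is equivalent in $A^\sharp$ to a subprojection of $q$.
\end{enumerate}
\end{lm}
\begin{proof}
The trace of a word in loops with coefficients in $M_\infty(A)$ is given by the Wick formula. One sums, over the non-crossing pairings which match each loop with itself, the product of the traces of the coefficients collected in each region. Such a distribution is determined by its covariance (see~\cite{ShlA}), and this gives two rules.
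\begin{itemize}
\item If $p\perp q$, attaching a loop $s$ at $p+q$ amounts to attaching three free pieces: a loop $psp$ at $p$, a loop $qsq$ at $q$, and the element $qsp$, which we call a \emph{bridge} from $p$ to $q$.
\item Attaching a loop at $p^{\oplus k}$ amounts to attaching $k^2$ loops at $p$. These are the diagonal entries and the rescaled real and imaginary parts of the entries above the diagonal.
\end{itemize}
Let $\mathcal L(p)$ stand for an infinite sequence of loops at $p$, so that $A^\sharp=A[\mathcal L(1)]$. By the second rule, $\mathcal L(p^{\oplus k})$ and $\mathcal L(p)$ give the same algebra over $A$. By the first rule and a reindexing of the pieces, $\mathcal L(p+q)$ absorbs countably many further loops at $p$, and likewise bridges from $p$ to $q$. Since every projection is dominated by some $1_k$, the family $\mathcal L(1)$ absorbs loops at any projection, and hence also bridges. This proves (1).

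If $p$ is full, then $1$ is equivalent to a subprojection of some $p^{\oplus k}$. So $\mathcal L(p)$ and $\mathcal L(1)$ absorb each other, which proves the first claim of (2). The corner of $A[\mathcal L(p)]$ at $p$ is $(A_p)^\sharp$.

For (3), we may assume that $p\perp q$. Let $c=qsp$ be a bridge, and let $U$ be a Haar unitary free over $A[s]$ at $q$. By~\eqref{sym}, $(p+U)s(p+U)^*$ is a loop over $A$, so $Uc$ is a bridge as well. By the Wick formula, $c^*c$ is free over $A$ at $p$ and has a free Poisson law of rate $\tau(q)/\tau(p)>1$. This law has no atoms, and its support is a compact interval in $(0,\infty)$. Hence $A[|c|]$ is obtained from $A$ by attaching a loop at $p$, and $w=c|c|^{-1}$ belongs to $M_\infty(A[s])$. By definition, $Uw$ is a free isometry over $A[|c|]$, and
$$A[Uc]=A[|c|][Uw].$$
Attaching a bridge thus amounts to attaching a loop and a free isometry. As loops and bridges are both absorbed, (3) follows.
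\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
Let $v$ go from $p$ to $q$, and $v'$ from $p'$ to $q'$. There is a projection $r$ such that $p\oplus q'\oplus r$ and $p'\oplus q\oplus r$ are equivalent. By Proposition~\ref{rules}(1), it is therefore enough to treat the case where $p'=p\oplus r$ and $q'=q\oplus r$, with $r\neq0$.

Split $v'$ into a free isometry $V$ from $r$ into $q\oplus r$, followed by an edge $v''$ over $A[V]$ from $p$ to $q''=(q\oplus r)-VV^*$. We have $[q'']=[q]$, so $q''$ and $q$ are equivalent in $A[V]^\sharp$ by cancellation. Moreover $A[V]^\sharp\cong A^\sharp$ over $A$ by Lemma~\ref{swindle}(3). Changing the order of the attachments, we get isomorphisms over $A$
$$A[v']^\sharp\cong A[V]^\sharp[v'']\cong A[V]^\sharp[v]\cong A^\sharp[v]\cong A[v]^\sharp.\qedhere$$
\end{proof}

\section{Absorption of semicircular variables}\label{absorb}

We now show that the stabilization can be removed.

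\begin{thm}\label{absorption}
\begin{enumerate}
\item Let $A$ be a tracial algebra and $B=A[v]$, where $v$ is an edge between two projections $p$ and $q$ which are diffuse in $A$. Assume that $q$ is full in $B$. Then $B_e\cong(B_e)^\sharp$ for every full projection $e\in M_\infty(B)$.
\item Every simple infinite-dimensional Bass--Serre algebra $B$ is isomorphic to $B^\sharp$.
\end{enumerate}
\end{thm}

The first item is proved in Section~\ref{proofabs}, after the preparations of Sections~\ref{seccocycle} and~\ref{secflow}. The second item follows from the first and from Proposition~\ref{goodedge}.

\subsection{A small cocycle}\label{seccocycle}
Let $G$ be the free group on two letters $z$ and $g$. Let $c:G\to\Z[G]$ be the map determined by
$$c(\gamma\gamma')=c(\gamma)+\gamma c(\gamma'),\qquad c(z)=0,\qquad c(g)=1-g.$$
The next lemma is a version of the cocycle lemma of~\cite{OAI,Shl}.

\begin{lm}\label{cocycle}
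Let $\eta>0$. For every sufficiently large $L$, there exist $w\in G$, with exponent sum $L$ in the letter $g$, and $h\in\R[G]$ such that
$$\|h\|_2\leq\eta\qquad\text{and}\qquad\|c(w)h-1\|_2\leq\eta.$$
\end{lm}
\begin{proof}
Let $L\geq3$. Define distinct positive integers $n_1,\ldots,n_L$ by $n_1+\cdots+n_j=L^j$, and set $y_j=z^{n_1}gz^{n_2}\cdots gz^{n_j}$ and $w=y_Lg$. Then
$$c(w)=T(1-g),\qquad T=y_1+\cdots+y_L.$$

We claim that $y_{a_1},\ldots,y_{a_r}$ are free generators whenever $a_1\geq2$ and $a_{k+1}\geq a_k+2$. Consider the positive words $y_{a_1}$ and $y_{a_k}^{-1}y_{a_{k+1}}$. In a reduced product of these words and their inverses, the $n_j$ being distinct, a letter $g$ can cancel only if it is the first letter of its word. The last $g$ of each word therefore survives, which proves the claim.

The moment $\tau((TT^*)^r)$ is the number of solutions of $y_{i_1}y_{j_1}^{-1}\cdots y_{i_r}y_{j_r}^{-1}=1$. For $L>r$, the exponent sum in $z$ forces $(j_k)$ to be a permutation of $(i_k)$. Apart from $O(L^{r-1})$ choices, the indices $i_k$ are at least $2$ and at mutual distance at least $2$. By the claim, the admissible permutations then correspond to the non-crossing pairings of $2r$ points. Hence $TT^*/L$ converges in moments to the free Poisson law of rate $1$, which has no atom at $0$.

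For $X$ in the group von Neumann algebra, let $\nu_X(a)$ be the trace of the spectral projection of $|X|$, or equivalently of $|X^*|$, on $[0,a)$. The min-max principle gives
$$\nu_{c(w)}(L^{1/8})\leq\nu_T(L^{1/4})+\nu_{1-g}(L^{-1/8})\longrightarrow0.$$
Set $X=c(w)$ and $h=X^*f(XX^*)$, where $f(s)=1/s$ for $s\geq L^{1/4}$ and $f(s)=0$ otherwise. Then $\|h\|_2\leq L^{-1/8}$ and $\|Xh-1\|_2^2=\nu_X(L^{1/8})$. Since $X$ is bounded and has real coefficients, we may replace the coefficients of $h$ by their real parts and truncate.
\end{proof}

\subsection{Trace-preserving flows}\label{secflow}
We take the assumptions of Theorem~\ref{absorption}(1). Replacing $A$ by a matrix algebra over $A$, we assume that $p,q\in A$ and $v,e\in B$. We rescale the trace so that $\tau(q)=1$, and we let $S$ be a loop over $B$ at $q$.

Let $\mathcal B$ be the universal $*$-algebra generated by $A$ and a symbol $v$, with the relations $v^*v=p$, $vv^*=q$ and $v=qvp$. Let $\mathcal D$ be obtained from it by adding a symbol $S=S^*=qSq$. Traces and norms of elements of these algebras are those of their images in $B[S]$. We use the notation
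$$(a\otimes b)\hs y=ayb,\qquad(a\otimes b)\hs(a'\otimes b')=aa'\otimes b'b.$$
We consider derivations $\partial:\mathcal B\to\mathcal Bq\otimes q\mathcal B$, for the outer bimodule structure, which vanish on $A$. If $\zeta\in q\mathcal Bq\otimes q\mathcal Bq$, then $\partial\hs\zeta:y\mapsto(\partial y)\hs\zeta$ is another one. We say that $\xi\in q\mathcal Bq$ is a \emph{conjugate} of $\partial$ if
$$(\tau\otimes\tau)(\partial y)=\tau(\xi y)\qquad(y\in\mathcal B).$$
If $\partial$ has conjugate $0$, the Leibniz rule applied to $ayb$ shows that $\partial\hs(a\otimes b)$ has conjugate
\begin{equation}\label{conj}
-b\,(\tau\otimes\id)(\partial a)-(\id\otimes\tau)(\partial b)\,a.
\end{equation}

The formulas $\partial_0v=i\,q\otimes v$ and $\partial_0v^*=-i\,v^*\otimes q$ are compatible with the relations, and they define such a derivation $\partial_0$. \emph{It has conjugate $0$.} Indeed, $v$ is an edge over $A[S]$, so by Proposition~\ref{rules}(1) the substitution $v\mapsto e^{itS}v$ preserves the trace on $\mathcal D$. Differentiating the trace of $Sy$ at $t=0$, we obtain
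$$0=\tau\big(S\,(\partial_0y\hs S)\big)=(\tau\otimes\tau)(\partial_0y).$$

\begin{lm}\label{flow}
Let $\zeta\in q\mathcal Bq\otimes q\mathcal Bq$. Assume that $H=\zeta\hs S$ is self-adjoint and that $\partial=\partial_0\hs\zeta$ has a self-adjoint conjugate $\xi$. Let $\delta$ be the $*$-derivation of $\mathcal D$ given by
$$\delta|_A=0,\qquad\delta v=iHv,\qquad\delta S=-\xi.$$
There is a one-parameter group $(\alpha_t)$ of trace-preserving automorphisms of $B[S]$ such that $\frac{d}{dt}\alpha_t(y)=\alpha_t(\delta y)$ in norm, for all $y\in\mathcal D$.
\end{lm}
\begin{proof}
We first show that $\tau\circ\delta=0$. For $y\in\mathcal B$, we have $\delta y=\partial y\hs S$, whose trace is zero. As $\tau\circ\delta$ is tracial, it remains to consider $y=Sb_1\cdots Sb_k$ with $b_j\in q\mathcal Bq$. Expand $\tau(\delta y)$ by the Wick formula. The terms can be grouped according to one occurrence of $S$ in $y$ and a non-crossing pairing of the $k-1$ others. Let $u$ be the product of the $b_j$ lying in the region of the chosen occurrence, read cyclically from this occurrence. Replacing the chosen $S$ by $-\xi$ contributes $-\tau(\xi u)$. Pairing it with the new $S$ in some $\delta b_j$ requires $b_j$ to lie in the same region, and the sum over $j$ contributes $(\tau\otimes\tau)(\partial u)$. The other regions give a common factor, so these two contributions cancel.

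The derivation $\delta$ vanishes on $A$ and sends $v,v^*,S$ to fixed polynomials, of degree at most $d$ for some $d\geq1$. For a monomial $y$ of degree $l$, this gives
$$\|\delta^ky\|\leq C_yK^k\,l(l+d)\cdots(l+(k-1)d),$$
with $K$ independent of $y$. Hence $\alpha_t(y)=\sum_kt^k\delta^ky/k!$ converges for $|t|<1/(Kd)$. It defines a $*$-homomorphism $\mathcal D\to B[S]$ which preserves the trace, and which therefore induces an isometric endomorphism of $B[S]$. For small $s$ and $t$, the series give $\alpha_s\alpha_t=\alpha_{s+t}$. These maps are thus automorphisms, and they extend to a one-parameter group with the stated derivative.
\end{proof}

\subsection{Proof of Theorem~\ref{absorption}(1)}\label{proofabs}
We keep the notation above. The proof is in three steps: we move a small part of $S$ into $B$, we iterate until almost all of $S$ lies in $B$, and we pass to the limit.

\subsection*{Step 1}
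Choose Haar unitaries $z\in A_q$ and $z'\in A_p$, and set $g=vz'v^*$. By Proposition~\ref{rules}(2), $z$ and $g$ are free Haar unitaries of $B_q$. We identify the group which they generate with $G$, its unit $1$ being $q$.

The Fock model allows us to write $S=\ell+\ell^*$ with $\ell^*b\ell=\tau(b)$ for $b\in B_q$ (see~\cite{ShlA}). If $\gamma_j\in G$ are distinct and $\gamma_j'\in G$ are distinct, it follows that
\begin{equation}\label{khin}
\Big\|\sum_j\lambda_j\,\gamma_jS\gamma_j'\Big\|\leq2\Big(\sum_j|\lambda_j|^2\Big)^{1/2}.
\end{equation}

For $h\in\R[G]$, set $\widehat h=\sum_\sigma h(\sigma)\,\sigma\otimes\sigma^{-1}$. Since $\partial_0z=0$ and $\partial_0g=i(q\otimes g-g\otimes q)$, we have $\partial_0\gamma=i\,\widehat{c(\gamma)}\,\gamma$ for all $\gamma\in G$. Observe that, for any of our derivations, an identity $\partial\gamma=i\,\widehat\kappa\,\gamma$ implies
\begin{equation}\label{slices}
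(\tau\otimes\id)(\partial\gamma)=i\kappa(1)\gamma,\qquad(\id\otimes\tau)(\partial\gamma^{-1})=-i\kappa(1)\gamma^{-1}.
\end{equation}
By~\eqref{conj}, the derivation $\partial_0\hs(\gamma\otimes\gamma^{-1})$ therefore has conjugate $0$.

Let $0<\eta\leq t\leq1$. Take $w$ and $h$ as in Lemma~\ref{cocycle}, and set $\kappa=c(w)h$. The derivation $\partial_1=\partial_0\hs\widehat h$ has conjugate $0$, and $\partial_1w=i\,\widehat\kappa\,w$. Put
$$\zeta_0=\frac1{2i}(q\otimes w^*-w\otimes q),\qquad Y=\zeta_0\hs S=\frac1{2i}(Sw^*-wS)=Y^*.$$
By~\eqref{conj} and~\eqref{slices}, the derivation $\partial_1\hs\zeta_0$ has conjugate
$$\xi=\frac{\kappa(1)}2(w+w^*).$$
We apply Lemma~\ref{flow} to $\zeta=\widehat h\hs\zeta_0$. Then $\delta v=i(\widehat h\hs Y)v$ and $\delta w=i(\widehat\kappa\hs Y)w$, and~\eqref{khin} gives
\begin{equation}\label{moves}
\|\delta v\|\leq2\eta,\qquad\Big\|\delta w-\frac12(S-wSw)\Big\|\leq2\eta.
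\end{equation}
The automorphism $\alpha_t$ fixes $A$ and moves $v$ by at most $2\eta$. Consequently, \emph{it moves any given element of $B$ by an amount which tends to $0$ with $\eta$}, whatever the choice of $w$ and $h$.

Set $Z=S-\frac12(wSw+w^*Sw^*)$. We have $\|S\|=2$, $|\kappa(1)-1|\leq\eta$, $\|\xi\|\leq2$ and $\|\delta w\|\leq4$. Together with~\eqref{moves}, this yields
$$\Big\|\delta^2S+\frac12Z\Big\|\leq6\eta,\qquad\|\delta Z\|\leq20.$$
We insert these bounds in the formula $\alpha_t(S)=S-t\xi+\int_0^t(t-s)\alpha_s(\delta^2S)\,ds$. As $\alpha_s$ is isometric and $\eta\leq t$, we obtain
\begin{equation}\label{onestep}
\|\alpha_t(S)-\Psi_w(S)+t\xi\|\leq5t^3,
\end{equation}
where
$$\Psi_w(y)=\Big(1-\frac{t^2}4\Big)y+\frac{t^2}8\,(wyw+w^*yw^*).$$
The map $\Psi_w$ is a contraction of $B[S]_q$, and it preserves $B_q$.

\subsection*{Step 2}
Let $\mathcal E\subset B$ be finite and let $\varepsilon>0$. We claim that there is a trace-preserving automorphism $\beta$ of $B[S]$, equal to the identity on $A$, such that
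\begin{equation}\label{dissip}
\|\beta(b)-b\|<\varepsilon\quad(b\in\mathcal E),\qquad\operatorname{dist}(\beta(S),B)<\varepsilon.
\end{equation}

Fix a small $t>0$ and set $m=\lceil t^{-5/2}\rceil$. We choose successively $m$ automorphisms $\alpha^{(1)},\ldots,\alpha^{(m)}$ as in Step~1, all with this value of $t$. Their words $w_j$ are taken with exponent sums $L_j>2(L_1+\cdots+L_{j-1})$. We require that each $\alpha^{(j)}$ move the elements of $\mathcal E$ by less than $\varepsilon/m$, and that
\begin{equation}\label{induct}
\big\|\alpha^{(j)}\cdots\alpha^{(1)}(S)-\Psi_{w_1}\cdots\Psi_{w_j}(S)-b_j\big\|\leq6jt^3
\end{equation}
for some $b_j\in B_q$, starting from $b_0=0$.

Assume that~\eqref{induct} holds for $j$. If the next parameter $\eta$ is small enough, then $\alpha^{(j+1)}$ moves $w_1,\ldots,w_j$ and $b_j$ so little that it sends $\Psi_{w_1}\cdots\Psi_{w_j}(S)+b_j$ to within $t^3$ of
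$$\Psi_{w_1}\cdots\Psi_{w_j}\big(\alpha^{(j+1)}(S)\big)+b_j.$$
Since the $\Psi_{w_i}$ are contractions preserving $B_q$, the estimate~\eqref{onestep} gives~\eqref{induct} for $j+1$.

Now we have
$$\Psi_{w_1}\cdots\Psi_{w_m}(S)=\sum_{\epsilon\in\{-1,0,1\}^m}\lambda_\epsilon\;w_1^{\epsilon_1}\cdots w_m^{\epsilon_m}\,S\,w_m^{\epsilon_m}\cdots w_1^{\epsilon_1},$$
where the $\lambda_\epsilon$ are nonnegative, have sum $1$, and are at most $(1-t^2/4)^m$. The words on the left of $S$ are distinct, because their exponent sums $\sum_j\epsilon_jL_j$ are distinct, and the same holds on the right. By~\eqref{khin}, the automorphism $\beta=\alpha^{(m)}\cdots\alpha^{(1)}$ satisfies
$$\operatorname{dist}(\beta(S),B)\leq6mt^3+2e^{-mt^2/8}.$$
The right-hand side tends to $0$ with $t$, which proves the claim.

\subsection*{Step 3}
Let $D=B[S_1,S_2,\ldots]$, where the $S_j$ are loops at $q$. As $q$ is full, $D\cong B^\sharp$ over $B$ by Lemma~\ref{swindle}(2). An automorphism of $B[S_j]$ given by Step~2 fixes $q$, so it extends to $D$ by fixing the other loops.

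Let us apply such automorphisms to $S_1,\ldots,S_k$ in turn, each of them nearly fixing the elements of $B$ produced by the previous ones. This gives~\eqref{dissip} for $S_1,\ldots,S_k$ simultaneously. Approximating by polynomials, we obtain the following: for all finite sets $\mathcal E\subset B$ and $\mathcal E'\subset D$ and all $\varepsilon>0$, some trace-preserving automorphism of $D$ moves $\mathcal E$ by less than $\varepsilon$ and sends $\mathcal E'$ to within $\varepsilon$ of $B$.

We conclude by a one-sided intertwining, as in~\cite[Section~2.3]{Ror}. Let $(b_i)$ and $(d_i)$ be dense sequences in $B$ and $D$, with $b_1=e$. We choose inductively automorphisms $\beta_n$ of $D$ and elements $b_{i,n}\in B$, for $i\leq n$, such that
\begin{itemize}
\item $\beta_n$ moves $b_1,\ldots,b_n$ and all the $b_{i,k}$ with $k<n$ by less than $2^{-n-1}$;
\item $\|\beta_n\cdots\beta_1(d_i)-b_{i,n}\|<2^{-n}$ for $i\leq n$.
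\end{itemize}
The maps $\beta_1^{-1}\cdots\beta_n^{-1}$ converge pointwise on $B$ to a trace-preserving isometric $*$-homomorphism $\theta:B\to D$. We have $\|\theta(b_{i,n})-d_i\|\leq2^{1-n}$, so $\theta$ is onto. Since $\|\theta(e)-e\|<1$, the projections $\theta(e)$ and $e$ are equivalent. Hence $B_e\cong D_e\cong(B_e)^\sharp$ by Lemma~\ref{swindle}(2). \qed

\subsection{Finding an edge with diffuse ends}
\begin{prop}\label{goodedge}
If $B=F[v_1,\ldots,v_m]$ is simple and infinite-dimensional, then $B=A[v]$ for a subalgebra $A$ and an edge $v$ over $A$ whose ends are diffuse in $A$.
\end{prop}
\begin{proof}
When an edge is split along one of its ends, the remaining edge has as its other end a projection which is free from the old corner, by Proposition~\ref{rules}(2). Lemma~\ref{diffuse} thus applies to this projection.

\emph{It is enough to find an edge with large ends.} Given such an edge from $p$ to $q$, split it if necessary so that its range becomes diffuse. The new source is still large. This follows from Lemma~\ref{diffuse}(1) if $p$ is diffuse, and from Lemma~\ref{diffuse}(2) otherwise, since $p$ then has a proper nonzero subprojection. Split again so that the source becomes diffuse. The range remains diffuse by Lemma~\ref{diffuse}(1).

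\emph{Reduction of the presentation.} Below, minimal means minimal in $M_\infty(F)$. Suppose that some $v_j$ has a minimal end which is not equivalent to its other end. As the two ends have the same trace, their central supports in $F$ are orthogonal, and $F[v_j]$ is finite-dimensional. We then replace $F$ by $F[v_j]$ and discard this edge. After finitely many such steps, each edge either has two non-minimal ends, or can be taken to be a Haar unitary at a minimal projection. If all the edges are of the second kind, simplicity forces $B=M_l(C^*_r(\F_k))$ with $k\geq2$, and any one of the edges will do.

Otherwise, let $v$ be an edge from $p$ to $q$ with non-minimal ends, and let $A'$ be generated by $F$ and the other edges. Every minimal projection under an end of one of the other edges is large in $A'$. This is clear for an edge of the second kind, and it follows from Lemma~\ref{diffuse}(2) for an edge of the first kind. Decompose $p$ and $q$ into minimal projections, which we call the \emph{pieces}.

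\emph{First case: some piece $p_2$ is equivalent to another piece, or to a projection under an end of another edge.} Replacing $v$ by $v^*$ if necessary, we assume that $p_2\leq p$. Set $p_1=p-p_2$ and $A=A'[vp_1]$. Then $vp_2$ is an edge over $A$ from $p_2$ to $q-vp_1v^*$. By Lemma~\ref{diffuse}(2), the following projections are large in $A$: the range $q-vp_1v^*$, every piece of $q$, and $vp'v^*$ for every piece $p'$ of $p_1$. The last one is equivalent to $p'$. So $p_2$ is equivalent to a large projection, and both ends of $vp_2$ are large.

\emph{Second case: there is no such piece.} The summands of $F$ which meet $p$ or $q$ generate with $v$ a direct summand of $B$, which must be all of $B$. Thus $B=F[v]$ and $B_q=\C^k*\C^l$ with $k,l\geq2$. An algebra $\C^2*\C^2$ has a nontrivial center, so we may assume that $p$ has at least three pieces. Let $p_1$ be one of least trace, and set $p_2=p-p_1$ and $q_2=vp_2v^*$.

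We have $\tau(q_2)\geq\frac23\tau(q)$, and $q$ has a proper subprojection in $M_\infty(F)$ of trace at least $\frac12\tau(q)$. By Lemma~\ref{diffuse}(2), $q_2$ strictly dominates a projection $f$ which is diffuse in $F[vp_1]$. Split the edge $vp_2$ along $q_2=(q_2-f)+f$. The remaining edge has range $f$. Its source is a proper subprojection of $p_2$, free from $F_{p_2}$. Since $p_2$ is not minimal, this source is large by Lemma~\ref{diffuse}(2).
\end{proof}

Let us note that a simple infinite-dimensional Bass--Serre algebra has a unique tracial state, by Theorems~\ref{absorption} and~\ref{avitzour}. It is not nuclear, since its tracial von Neumann algebra contains a free group factor.

\section{The classification}\label{classif}

In this section, we combine the two previous ones and then turn to examples.

\begin{thm}\label{main}
Let $B$ and $B'$ be simple infinite-dimensional Bass--Serre algebras, with tracial states $\tau$ and $\tau'$. They are isomorphic if and only if $K_1(B)\cong K_1(B')$ and there is a group isomorphism $\varphi:K_0(B)\to K_0(B')$ such that
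$$\varphi([1])=[1]\qquad\text{and}\qquad\tau'_*\circ\varphi=\tau_*.$$
\end{thm}

\subsection{Proof of Theorem~\ref{main}}
The conditions are necessary because the traces are unique. Assume that they hold. Write $B=A_e$ and $B'=A'_{e'}$, where
$$A=F[v_1,\ldots,v_m],\qquad A'=F'[v'_1,\ldots,v'_{m'}],$$
and identify the $K$-groups of $B$ and $B'$ with those of $A$ and $A'$. We shall realize $B$ and $B'$ as two equivalent corners of the same algebra.

\subsection*{Step 1}
Let $E=F\oplus F'$, with the sum of the traces. For a finite list $\mathbf y$ of elements of trace zero in $K_0(E)$, let $C(\mathbf y)$ be obtained from $E^\sharp$ by attaching, for each term of $\mathbf y$, an edge of this class with ends in $M_\infty(E)$. By Theorem~\ref{class}, $C(\mathbf y)$ is well defined up to an isomorphism over $E$.

We claim that it depends only on the length of $\mathbf y$ and on the subgroup which $\mathbf y$ generates. It does not change when the terms are permuted, nor when one of them is replaced by its opposite. It does not change either when $y_i$ is replaced by $y_i\pm y_j$ with $j\neq i$. Indeed, attach the $i$-th edge last. The class $y_j$ vanishes in the algebra generated by $E$ and the other edges, and Theorem~\ref{class} applies over this algebra. By the Euclidean algorithm, these operations connect any two generating lists of the same length of a free abelian group. This proves the claim.

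\subsection*{Step 2}
Let $R$ be the kernel of the map
$$K_0(E)=K_0(F)\oplus K_0(F')\longrightarrow K_0(A)$$
which is the canonical surjection on $K_0(F)$, and the canonical surjection followed by $\varphi^{-1}$ on $K_0(F')$. The trace vanishes on $R$.

Choose a minimal projection $f_k$ in each of the $a$ simple summands of $F'$, and choose $\lambda_k\in K_0(F)$ such that $[f_k]-\lambda_k\in R$. Let $x_j$ be the class of $v_j$. By Proposition~\ref{ktheory}, the list
$$\mathbf y=\big(x_1,\ldots,x_m,\ [f_1]-\lambda_1,\ldots,[f_a]-\lambda_a\big)$$
generates $R$, and its length is $\operatorname{rank}R+\operatorname{rank}K_1(A)$. Exchanging the roles of $A$ and $A'$ gives a second list $\mathbf y'$ which generates $R$. It has the same length, since $K_1(A)\cong K_1(A')$. By Step~1, we can identify $C(\mathbf y)$ and $C(\mathbf y')$ over $E$. We call this algebra $C$.

\subsection*{Step 3}
We show that $C_{1_F}\cong A^\sharp$ over $F$. Attaching the first $m$ edges to $E$ gives $A\oplus F'$. By Lemma~\ref{swindle}(1), we may attach a sequence of loops at $1_F$ without changing $C$. Therefore, over $E$,
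$$C\cong(A^\sharp\oplus F')[u_1,\ldots,u_a]^\sharp,$$
where $u_k$ is an edge of class $[f_k]-\lambda_k$. Since $\lambda_k$ has the trace of $f_k$, which is positive, Lemma~\ref{swindle}(3) provides a projection $r_k\in M_\infty(A^\sharp)$ of class $\lambda_k$. By Theorem~\ref{class}, we may take $u_k$ to be an edge from $f_k$ to $r_k$.

In the algebra $N=(A^\sharp\oplus F')[u_1,\ldots,u_a]$, the projection $1_F$ is then full. Moreover $N_{1_F}=A^\sharp$, because $f_kF'f_l=\delta_{kl}\C f_k$. Lemma~\ref{swindle} now gives, over $F$,
$$C_{1_F}\cong(N^\sharp)_{1_F}\cong(A^\sharp)^\sharp\cong A^\sharp.$$
In the same way, $C_{1_{F'}}\cong(A')^\sharp$ over $F'$.

\subsection*{Step 4}
Through these two isomorphisms, we regard $e$ and $e'$ as projections of $M_\infty(C)$. By Proposition~\ref{ktheory}, their classes come from elements $\lambda\in K_0(F)$ and $\lambda'\in K_0(F')$. As $\varphi([e])=[e']$, we have $\lambda-\lambda'\in R$, and $R$ is sent to zero in $K_0(C)$. By cancellation, $e$ and $e'$ are equivalent in $C$. Theorem~\ref{absorption}(2) and Lemma~\ref{swindle}(2) finally give
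$$B\cong B^\sharp\cong(A^\sharp)_e\cong C_e\cong C_{e'}\cong((A')^\sharp)_{e'}\cong(B')^\sharp\cong B'.\qquad\qed$$

\subsection{Examples}
We return first to the unitary dual group. Recall that $\Ur1=C(\T)$.

\begin{cor}
The algebras $\Ur n$, for $n\geq2$, are all isomorphic. For $r\geq2$ and arbitrary $n_1,\ldots,n_r\geq1$, we have
$$\Ur{n_1}*\cdots*\Ur{n_r}\cong C^*_r(\F_r).$$
\end{cor}
\begin{proof}
For $r\geq1$, this free product is $\C[v_1,\ldots,v_r]$, where $v_j$ is an edge from $1_{n_j}$ to itself. By Proposition~\ref{ktheory}, $K_0=\Z[1]$ and $K_1=\Z^r$. Its $n_r$-th matrix algebra is $M_{n_r}(\C[v_1,\ldots,v_{r-1}])*C(\T)$. By Theorem~\ref{avitzour}, it is simple unless $r=n_1=1$. The case $n_1=\cdots=n_r=1$ is $C^*_r(\F_r)$.
\end{proof}

\begin{cor}
Let $k,l,k',l'\geq2$. Then $M_k(\C)*M_l(\C)\cong M_{k'}(\C)*M_{l'}(\C)$ if and only if $\gcd(k,l)=\gcd(k',l')$ and $kl=k'l'$.
\end{cor}
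\begin{proof}
These algebras are simple by Theorem~\ref{avitzour}. With $d=\gcd(k,l)$, we have $K_1=0$ and $K_0=\Z^2/\Z(k,-l)\cong\Z\oplus\Z/d$. The range of the trace is $\frac d{kl}\Z$. The class of the unit is divisible by $d$, so it is $(kl/d,0)$ once the generator of $\Z$ is chosen with positive trace. The invariant is thus equivalent to the pair $(d,kl)$.
\end{proof}

By Section~\ref{examples}, Theorem~\ref{main} applies to all the finitely generated virtually free groups $\Gamma\neq\{1\}$ for which $C^*_r(\Gamma)$ is simple. For free products, the answer takes a particularly short form.

\begin{cor}
Consider the groups $\Gamma=G_1*\cdots*G_r*\F_s$, with $r\geq1$, $s\geq0$ and $G_i$ finite, which are not virtually cyclic. Let $k_i$ be the number of conjugacy classes of $G_i$. A complete isomorphism invariant of $C^*_r(\Gamma)$ is given by the three integers
$$s,\qquad k=\sum_i(k_i-1),\qquad N=\operatorname{lcm}(|G_1|,\ldots,|G_r|).$$
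\end{cor}
\begin{proof}
The algebra is simple by Theorem~\ref{avitzour}. The regular representation of $G_i$ contains the trivial one exactly once, so its class is part of a basis of $K_0(\C[G_i])$. Proposition~\ref{ktheory} then gives $K_0=\Z[1]\oplus\Z^k$ and $K_1=\Z^s$. The range of the trace is $\frac1N\Z$, so the three integers are invariants.

Conversely, $(K_0,[1],\tau_*)$ is determined by the surjection $\Z^k\to\frac1N\Z/\Z$ induced by the trace, up to $\mathrm{GL}_k(\Z)$. When $k\geq2$, all such surjections are equivalent by the Euclidean algorithm. When $k\leq1$, we have $N\leq2$ and there is only one.
\end{proof}

For instance, $\mathrm{PSL}_2(\Z)=\Z/2*\Z/3$ and $\Z/2*\mathfrak S_3$ both have $(s,k,N)=(0,3,6)$. Their reduced $C^*$-algebras are therefore isomorphic, although their Euler characteristics are $-1/6$ and $-1/3$.

\begin{thebibliography}{99}

\bibitem{Avi} D.~Avitzour, Free products of $C^*$-algebras, \emph{Trans. Amer. Math. Soc.} 271 (1982).

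\bibitem{BB} S.~T. Belinschi and H.~Bercovici, Atoms and regularity for measures in a partially defined free convolution semigroup, \emph{Math. Z.} 248 (2004).

\bibitem{Brown} L.~G. Brown, Ext of certain free product $C^*$-algebras, \emph{J. Operator Theory} 6 (1981).

\bibitem{CU} G.~C\'ebron and M.~Ulrich, Haar states and L\'evy processes on the unitary dual group, \emph{J. Funct. Anal.} 270 (2016).

\bibitem{Dyk} K.~Dykema, Free products of hyperfinite von Neumann algebras and free dimension, \emph{Duke Math. J.} 69 (1993).

\bibitem{DHR} K.~Dykema, U.~Haagerup and M.~R{\o}rdam, The stable rank of some free product $C^*$-algebras, \emph{Duke Math. J.} 90 (1997).

\bibitem{DR} K.~Dykema and M.~R{\o}rdam, Projections in free product $C^*$-algebras, \emph{Geom. Funct. Anal.} 8 (1998).

\bibitem{FF} P.~Fima and A.~Freslon, Graphs of quantum groups and $K$-amenability, \emph{Adv. Math.} 260 (2014).

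\bibitem{FG} P.~Fima and E.~Germain, The $KK$-theory of amalgamated free products, \emph{Adv. Math.} 369 (2020).

\bibitem{HP} M.~Hartglass and D.~Penneys, $C^*$-algebras from planar algebras II: the Guionnet--Jones--Shlyakhtenko $C^*$-algebras, \emph{J. Funct. Anal.} 267 (2014).

\bibitem{HiP} I.~Hirshberg and N.~C. Phillips, An isomorphism theorem for infinite reduced free products, preprint (2026).

\bibitem{McC} K.~McClanahan, $C^*$-algebras generated by elements of a unitary matrix, \emph{J. Funct. Anal.} 107 (1992).

\bibitem{NS} A.~Nica and R.~Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge University Press, 2006.

\bibitem{OAI} OpenAI, An isomorphism of the free group factors, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{PV} M.~Pimsner and D.~Voiculescu, $K$-groups of reduced crossed products by free groups, \emph{J. Operator Theory} 8 (1982).

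\bibitem{Rob} L.~Robert, Selfless $C^*$-algebras, \emph{Adv. Math.} 478 (2025).

\bibitem{Ror} M.~R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{SW} P.~Scott and C.~T.~C. Wall, Topological methods in group theory, in \emph{Homological group theory}, London Math. Soc. Lecture Note Ser. 36, 1979.

\bibitem{ShlA} D.~Shlyakhtenko, $A$-valued semicircular systems, \emph{J. Funct. Anal.} 166 (1999).

\bibitem{Shl} D.~Shlyakhtenko, On the isomorphism of semicircular algebras: free complementation in free group factors, arXiv:2610.19590.

\bibitem{Ueda} Y.~Ueda, HNN extensions of von Neumann algebras, \emph{J. Funct. Anal.} 225 (2005).

\bibitem{Voi} D.~Voiculescu, Dual algebraic structures on operator algebras related to free products, \emph{J. Operator Theory} 17 (1987).

\bibitem{VDN} D.~Voiculescu, K.~Dykema and A.~Nica, \emph{Free random variables}, CRM Monograph Series 1, Amer. Math. Soc., 1992.

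\bibitem{Win} W.~Winter, Structure of nuclear $C^*$-algebras: from quasidiagonality to classification and back again, \emph{Proceedings of the ICM}, 2018.

\end{thebibliography}

\end{document}
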